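\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\M}{\mathcal M_{g,n}}
\newcommand{\oM}{\overline{\mathcal M}_{g,n}}
\newcommand{\hM}{\widehat{\mathcal M}_{g,n}}
\newcommand{\hC}{\widehat{\mathcal C}_{g,n}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\TZ}{\mathrm{TZ}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\fib}{\int_{\mathrm{fib}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Convergent boundary expansions]{Convergent boundary expansions of the Weil--Petersson and fiber metrics}
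\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Melrose and Zhu showed that the fiber hyperbolic metrics and the Weil--Petersson metric have asymptotic expansions, possibly with logarithmic terms, at the boundary of $\oM$. We show that there are no logarithmic terms and that the expansions converge. More precisely, near every stratum the metrics are given exactly, including all exponentially small terms, by convergent power series in the plumbing parameters $t_j$, their conjugates and the variables $1/\log(1/|t_j|)$. A Weil--Petersson potential is the maximum of an explicit expression involving one real-analytic function, and the maximum is attained at the lengths of the short geodesics. The Takhtajan--Zograf metrics and the Fenchel--Nielsen coordinates have the same regularity, and all these objects are definable in $\R_{\mathrm{an},\exp}$. No choice of holomorphic coordinates removes the exponentially small terms from the Weil--Petersson metric.
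\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

For $2g-2+n>0$ the moduli space $\M$, of dimension $N=3g-3+n$, is compactified by adding stable curves. Each fiber of the universal curve over $\oM$, with its nodes and marked points removed, carries a complete hyperbolic metric. These fiber metrics determine the Weil--Petersson metric, in which a harmonic Beltrami differential $\nu$ has squared norm $\int|\nu|^2dA$. (This is $\pi^2$ times the normalization in \cite{MZ}.)

Consider an orbifold chart centered at a curve with $k$ nodes. Holomorphic coordinates $(t,\tau)\in\C^k\times\C^{N-k}$ centered there are \emph{admissible} if the boundary is $t_1\cdots t_k=0$. Write
\begin{equation}\label{eq:s}
t_j=\exp(-1/s_j+i\theta_j).
\end{equation}
Then $(s,\theta,\tau)$, with $s_j\ge0$, are coordinates on the real resolution $\hM$ introduced by Melrose and Zhu \cite{MZ}. The corresponding resolution $\hC$ of the universal curve, and the model fiber metrics on it, are recalled in \S\ref{sec:plumb}.

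The leading behaviour of the Weil--Petersson metric is due to Masur \cite{Masur}. First corrections, for it and for the fiber metrics, were found by Wolpert \cite{W90} and Obitsu and Wolpert \cite{OW}. Wolf \cite{Wolf} obtained analytic expansions of degenerating metrics in a parametrization by harmonic maps, which is not holomorphic. The strongest results we know in holomorphic coordinates are those of Melrose and Zhu \cite{MZ1,MZ} and Mazzeo and Swoboda \cite{MS}. By \cite{MZ}, the fiber metrics and the Weil--Petersson metric are \emph{log-smooth}: they have asymptotic series in powers of the boundary defining functions and of their logarithms. This leaves open whether the logarithms occur, whether the series converge, and what lies beyond all orders. We answer all three questions.

Call a function on $\hM$ or $\hC$ \emph{exp-analytic} if it is locally a real-analytic function of the resolved coordinates together with the holomorphic defining functions of the divisors. The basic example is the algebra $\cA$ of convergent power series in
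\[
(s,\ t,\ \bar t,\ \tau,\ \bar\tau),
\]
evaluated subject to \eqref{eq:s}. An exp-analytic function is $C^\infty$ up to the boundary and its Taylor series at every point converges; see the Appendix.

\begin{theorem}\label{thm:fiber}
The hyperbolic fiber metric is $e^{2f}$ times the model metric, where $f$ is exp-analytic on $\hC$. In particular $f$ is smooth, its boundary expansions contain no logarithms, and they converge.
\end{theorem}

Let $\ell_j$ be the length of the geodesic which is pinched as $t_j\to0$. We write $g=\pa\dbar\Phi$ to mean $g_{a\bar b}=\pa_a\pa_{\bar b}\Phi$.

\begin{theorem}\label{thm:WP}
In any admissible coordinates there are $\epsilon>0$ and a real-analytic function $F(\mu,t,\tau)$ near $0\in\R^k\times\C^k\times\C^{N-k}$ such that, for small $(t,\tau)$ with all $t_j\neq0$, we have $g_{\WP}=\pa\dbar\Phi$, where
\begin{equation}\label{eq:max}
\Phi(t,\tau)=\max_{|\lambda_j|<\epsilon}\Big\{\sum_{j=1}^k\big(4\pi^2\lambda_j+\pi\lambda_j^2\log|t_j|^2\big)+F(\lambda_1^2,\dots,\lambda_k^2,t,\tau)\Big\}.
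\end{equation}
The maximum is attained only at $\lambda_j=\ell_j/2\pi$. The potential $\Phi$, and the coefficients of $g_{\WP}$ in the frame $dt_j/t_j$, $d\tau_i$, belong to $\cA$. At the maximum,
\begin{equation}\label{eq:gWP}
\begin{gathered}
g_{\WP}=\sum_j\lambda_j^3|\sigma_j|^2+\sum_{j,l}\lambda_j^3\lambda_l^3\,b_{jl}\,\sigma_j\bar\sigma_l+\pa'\dbar'F,\\
\sigma_j=\frac{dt_j}{t_j}+\frac1\pi\pa'F_{\mu_j},\qquad b_{jl}\in\cA,
\end{gathered}
\end{equation}
where $\pa'$ is taken with $\mu$ held fixed. The function $F(0,0,\tau)$ is a potential for the Weil--Petersson metric of the stratum $t=0$.
\end{theorem}

The domain of convergence is uniform. For the plumbing coordinates of \S\ref{sec:plumb} and $\tau=0$, the series for $F$, $\Phi$ and $\ell_j$ converge on a polydisc whose radius does not depend on $g$, $n$ or the nodal curve (Proposition~\ref{prop:uniform}).

The shape of \eqref{eq:max} was predicted in the physics literature. For a pants decomposition it arises from a formal saddle point evaluation of Liouville correlation functions; see Zamolodchikov and Zamolodchikov \cite{ZZ} and Hadasz, Jask\'olski and Pi\c{a}tek \cite{HJP}. It is used to compute the metric on $\mathcal M_{0,4}$ in \cite{HMN}. When $k=N$ we also prove the predicted splitting of $F$ into holomorphic and antiholomorphic parts (Proposition~\ref{prop:factor}). We do not identify these parts with limits of conformal blocks.

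\begin{corollary}\label{cor:length}
The lengths of the short geodesics satisfy $\ell_j=2\pi^2s_j(1+s_je_j)$ with $e_j\in\cA$.
\end{corollary}

In \cite{MZ} the functions $e_j$ are shown to be log-smooth. It is observed there that the analyticity of $\ell_j$ in $s_j$ asserted by Wolf and Wolpert \cite{WW} would exclude logarithms, but that the argument for it contains an error. Corollary~\ref{cor:length} gives analyticity once $t$ and $\bar t$ are adjoined as variables. The Ricci and Takhtajan--Zograf metrics are treated in \S\ref{sec:ricci}.

Next, complete the short geodesics to a pants decomposition. Let $\omega_j$ be the twist angle about the $j$th short geodesic, with the sign convention of \S\ref{sec:FN}, and let $\beta$ denote the lengths and twists of the other $N-k$ curves. Put $q_j=\exp(-2\pi^2/\ell_j+i\omega_j)$ and $\ell^2=(\ell_1^2,\dots,\ell_k^2)$.

\begin{theorem}\label{thm:FN}
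The functions $\log(q_j/t_j)$ and $\beta$ are real-analytic functions of $(\ell^2,t,\tau)$ near the origin. Conversely, $t$ and $\tau$ are real-analytic functions of $(\ell^2,q,\beta)$. Hence $\cA$ is also the algebra of convergent power series in $(\ell,q,\bar q,\beta-\beta(0))$.
\end{theorem}

This has a global consequence in the o-minimal structure $\R_{\mathrm{an},\exp}$ of \cite{DM}. It is the analogue for curves of the theorem of Peterzil and Starchenko \cite{PS} on the moduli of abelian varieties.

\begin{corollary}\label{cor:def}
The fiber metrics and the Weil--Petersson, Ricci and Takhtajan--Zograf metrics are definable in $\R_{\mathrm{an},\exp}$. For any pants decomposition and any $B>0$, so is the map to $\M$ from the set of Fenchel--Nielsen coordinates with all lengths in $(0,B]$ and all twist angles in $[0,2\pi]$.
\end{corollary}

Finally, exp-analyticity cannot be improved to analyticity on $\hM$.

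\begin{theorem}\label{thm:sharp}
In any admissible coordinates and for any $j\le k$, the metric $g_{\WP}$ is not invariant under $\pa_{\theta_j}$ on any open set. At every boundary point of $\hM$, some coefficient of $g_{\WP}$ in the frame $dt_j/t_j$, $d\tau_i$ is not real-analytic.
\end{theorem}

\section{Plumbing families}\label{sec:plumb}

Fix a stable curve $X_0$ with $k\ge0$ nodes. Let $\Sigma$ be the complement of its nodes and marked points, $g_0$ the complete hyperbolic metric on $\Sigma$, and $P$ the set of cusps. Each node gives a pair $p,p'\in P$. At each cusp there is a holomorphic coordinate $z_p$ with
\[
g_0=y_p^{-2}|dz_p/z_p|^2,\qquad y_p=-\log|z_p|,
\]
on $\{y_p>\pi\}$, and these regions are disjoint \cite[Theorem 4.4.6]{Buser}. Set
\[
D_p=\{y_p\ge4\},\qquad Z_p=\{4\le y_p\le8\},\qquad K=\Sigma\setminus\bigcup_p\{y_p>8\}.
\]

Choose $N-k$ disjoint coordinate discs $\{|\eta_i|<1\}$ away from the $D_p$, such that no non-zero integrable holomorphic quadratic differential on $\Sigma$ vanishes at all their centers. For small $\tau$, define a new complex structure $\Sigma_\tau$ by using $\eta_i+\tau_i\chi(\eta_i)/\eta_i$ as the coordinate on the $i$th disc. Here $\chi$ is smooth, vanishes near $0$ and equals $1$ for $|\eta_i|\ge\frac12$. If $\nu_\tau$ is the Beltrami coefficient of this coordinate, replacing $|d\eta_i|^2$ by $|d\eta_i+\nu_\tau d\bar\eta_i|^2$ in $g_0$ gives a conformal metric $g_\tau$ on $\Sigma_\tau$. It is analytic in $\tau$ and equals $g_0$ on the $D_p$. Throughout, \emph{analytic} means real-analytic, possibly with values in a Banach space.

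For $|t_j|<e^{-20}$, replace the two discs $D_p$, $D_{p'}$ at the $j$th node by the \emph{neck}
\[
\{(z_p,z_{p'}):z_pz_{p'}=t_j,\ |z_p|,|z_{p'}|\le e^{-4}\}.
\]
The resulting curves $X_{t,\tau}$ all contain $K$. They form a Kuranishi family for $X_0$, so $(t,\tau)$ are admissible coordinates near $0$ \cite[Chapter XI]{ACG}.

The resolution $\hC$ of \cite{MZ} has three kinds of chart, each with a model fiber metric.
\begin{enumerate}
\item Away from the nodes and marked points, adjoin a holomorphic fiber coordinate $\eta$ to $(s,\theta,\tau)$. The model is $|d\eta|^2$.
\item At a marked point $p$, adjoin $1/y_p\ge0$ and $\arg z_p$. The model is $y_p^{-2}|dz_p/z_p|^2$.
\item At the $j$th node, replace $(s_j,\theta_j)$ by $\arg z_p$, $\arg z_{p'}$ and
\[
\rho=\frac1{y_p}+\frac1{y_{p'}}\ge0,\qquad w=\frac{y_p}{y_p+y_{p'}}\in[0,1].
\]
Then $1/y_p=\rho(1-w)$, $1/y_{p'}=\rho w$ and $s_j=\rho w(1-w)$. The model is $\rho^2|dz_p/z_p|^2$.
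\end{enumerate}
Up to smooth positive factors, the models are the Hermitian metrics on the rescaled fiber tangent bundle used in \cite{MZ1,MZ}.

The proofs of Theorems~\ref{thm:fiber} and \ref{thm:WP} have three steps.
\begin{enumerate}
\item On each neck we use an exact solution of the curvature equation, in an unknown holomorphic coordinate. Its length parameter is treated as \emph{independent} of $t_j$ (\S\ref{sec:collar}).
\item Matching these solutions to a metric on $K$ is then a regular analytic problem, in which $\log|t_j|$ does not appear (\S\ref{sec:match}).
\item The two halves of each neck fit together when one real equation holds. This is the only place where $s_j$ enters (\S\ref{sec:close}). The same equations describe the critical point in \eqref{eq:max} (\S\S\ref{sec:action}--\ref{sec:WP}).
\end{enumerate}

We write $\cO$ for the analytic germs at $0$ in the independent variables $(\mu,t,\tau)$. A constant is \emph{absolute} if it does not depend on $g$, $n$ or $X_0$. The Laplacian $\Delta$ is non-positive.

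\section{Collar metrics}\label{sec:collar}

The function $S(\mu,x)=\sin(\sqrt\mu\,x)/\sqrt\mu$ is entire in $(\mu,x)$, and $S(0,x)=x$. Since $SS_{xx}-S_x^2=-1$, the metric $S(\mu,x)^{-2}(dx^2+d\phi^2)$ has curvature $-1$ wherever $S\ne0$.

Let $\cB$ be the real Banach space of power series $\alpha(z)=\sum_{m\ge0}c_mz^m$ with $c_0$ real and
\[
\|\alpha\|=\sum_m(1+m)|c_m|e^{-4m}<\infty.
\]
Take $\alpha=(\alpha_p)\in\cB^P$ with all $\|\alpha_p\|\le1/10$, and put $a_p=\alpha_p(0)$. If $p,p'$ form the $j$th node, set $\mu_p=\mu_j$, $A_j=a_p+a_{p'}$ and
\begin{equation}\label{eq:xi}
\xi_p=\log z_p+\alpha_p(z_p)-\alpha_{p'}(t_j/z_p)+a_{p'}.
\end{equation}
At a marked point set $\mu_p=0$ and $\xi_p=\log z_p+\alpha_p(z_p)$. In both cases write $\xi_p=-x_p+i\phi_p$, and let $\xi_p'$ be the derivative with respect to $\log z_p$. On a neck, $\xi_p'=1+z_p\alpha_p'(z_p)+z_{p'}\alpha_{p'}'(z_{p'})=\xi'_{p'}$. In all cases
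\begin{equation}\label{eq:small}
|\xi_p'-1|\le1/5,\qquad|x_p-y_p|\le1/5.
\end{equation}
Since $\Re\xi_p'>0$ on a convex strip, $\xi_p$ embeds the neck, or $D_p$, in $\C/2\pi i\mathbb Z$, and $x_p$ increases with $y_p$. For $t_j\ne0$, adding the two formulas \eqref{eq:xi} gives
\begin{equation}\label{eq:sum}
x_p+x_{p'}=\frac1{s_j}-A_j,\qquad\phi_p+\phi_{p'}=\theta_j\pmod{2\pi}.
\end{equation}

For small $\mu$, the \emph{collar metric} on $Z_p$ is
\begin{equation}\label{eq:collar}
\frac{|d\xi_p|^2}{S(\mu_p,x_p)^2}=e^{2v_p}g_0,\qquad v_p=\log|\xi_p'|+\log y_p-\log S(\mu_p,x_p).
\end{equation}
It has curvature $-1$, and $v_p=0$ when $\alpha$ and $\mu$ vanish.

Let $\cW$ be the Banach algebra of real functions on the circle with absolutely summable Fourier series. The restrictions of $v_p$ to $\{y_p=4\}$ and $\{y_p=8\}$ are analytic in $(\alpha,\mu,t)$ near $0$, with values in $\cW$ and $C^{2,1/2}$ respectively. Indeed, on either circle $\xi_p'$ and $x_p$ are affine in $\alpha$. They depend on $t_j$ through the convergent power series $\sum c_mt_j^mz_p^{-m}$ of $\alpha_{p'}$, its derivative and their conjugates. These are then substituted in the analytic functions $\log$ and $S$. With $t$ and $\bar t$ treated as independent, and the maximum norm on products, the complexified maps are bounded by an absolute constant on a ball of absolute radius.

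\section{The matching equation}\label{sec:match}

\begin{proposition}\label{prop:match}
There are analytic maps $(\mu,t,\tau)\mapsto\alpha\in\cB^P$ and $(\mu,t,\tau)\mapsto v\in C^{2,1/2}(K)$, defined near $0$ and vanishing there, such that $e^{2v}g_\tau$ has curvature $-1$ and equals the collar metric on each $Z_p$. For $\tau=0$ they extend holomorphically to a polydisc in $(\mu,t,\bar t)$ of absolute radius, on which $\|\alpha_p\|\le1/10$.
\end{proposition}

\begin{proof}
We use the implicit function theorem in the following form. Suppose that a holomorphic map of Banach spaces vanishes at $0$, is bounded by $C$ on the ball of radius $1/C$, and has a partial derivative at $0$ with inverse of norm at most $C$. Then the implicit function is holomorphic on a ball whose radius depends only on $C$.

Let $\kappa_\tau$ be the curvature of $g_\tau$, and consider first the Dirichlet problem
\begin{equation}\label{eq:liou}
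\Delta_\tau v=\kappa_\tau+e^{2v}\ \text{ on }K,\qquad v|_{\pa K}=f.
\end{equation}
At $(v,f,\tau)=0$ its linearization is the Dirichlet problem for $\Delta_0-2$, which is invertible. So \eqref{eq:liou} has a solution $v=\mathcal P(f,\tau)\in C^{2,1/2}(K)$ which is analytic in small $f\in C^{2,1/2}(\pa K)$ and $\tau$. The bound on the inverse is absolute if H\"older norms are measured on unit balls in the universal cover. Indeed, the maximum principle bounds the supremum norm, and the Schauder constants are absolute because the preimage of $K$ is the complement of horoballs at mutual distance at least $2\log2$.

Now let $f$ be the restriction of the $v_p$ to the circles $\{y_p=8\}$, and define
\[
\mathcal F(\alpha;\mu,t,\tau)=\Big(\big(v_p-\mathcal P(f,\tau)\big)\big|_{y_p=4}\Big)_{p\in P}\in\cW^P.
\]
This map is analytic, since $C^2$ embeds in $\cW$, and it vanishes at the origin. Suppose that $\mathcal F=0$. Then $v_p$ and $v=\mathcal P(f,\tau)$ both solve $\Delta_0v=e^{2v}-1$ on $Z_p$, with the same values on both boundary circles. By the maximum principle they agree on $Z_p$. It therefore suffices to invert $D_\alpha\mathcal F(0)$.

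At the origin the two cusps at a node decouple. The variation of $v_p$ in the direction $\dot\alpha_p=\sum c_mz^m$ is
\[
\dot v_p=\Re\sum_m\Big(m+\frac1{y_p}\Big)c_mz_p^m .
\]
The map $M:\dot\alpha\mapsto(\dot v_p|_{y_p=4})_p$ is thus an isomorphism $\cB^P\to\cW^P$ with absolute bounds. We have $D_\alpha\mathcal F(0)=(1-Q)M$, where $Q\varphi$ is defined as follows. Take the functions $\dot v_p$ equal to $\varphi$ on the circles $y_p=4$, solve $(\Delta_0-2)\dot v=0$ on $K$ with their values on $\pa K$, and restrict $\dot v$ to the circles $y_p=4$.

Both $\dot v_p$ and $1/y_p$ are annihilated by $\Delta_0-2$ on $D_p$ and tend to $0$ at the cusp. Hence $|\dot v_p|\le(4/y_p)\|\varphi\|_\infty$. On $\pa K$, where $y_p=8$, this bound is $\frac12\|\varphi\|_\infty$. The maximum principle on $K$ and interior estimates give
\[
\|Q\varphi\|_\infty\le\tfrac12\|\varphi\|_\infty,\qquad\|Q\varphi\|_{\cW}\le C\|\varphi\|_\infty,
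\]
with $C$ absolute. So $\|Q^m\|\le2^{1-m}C$ on $\cW^P$, and $1-Q$ has an inverse with an absolute bound. The implicit function theorem gives both assertions.
\end{proof}

The matching on two circles is the classical alternating method of Schwarz. From now on $\alpha$ and $v$ denote this solution. In particular $a_p$ and $A_j$ belong to $\cO$.

\section{Closing the necks}\label{sec:close}

Let all $t_j\ne0$, let $\mu_j=\lambda_j^2$ with $0<\lambda_j<1/6$ small, and put
\begin{equation}\label{eq:h}
h_j=\lambda_j\Big(\frac1{s_j}-A_j(\mu,t,\tau)\Big)-\pi .
\end{equation}
By \eqref{eq:sum}, $\lambda_jx_p+\lambda_jx_{p'}=\pi+h_j$ on the $j$th neck. When all $h_j\ge0$ we extend $e^{2v}g_\tau$ to a metric $g^\lambda$ on $X_{t,\tau}$. At a marked point we use $x_p^{-2}|d\xi_p|^2$ on all of $D_p$. On the $j$th neck we use
\begin{equation}\label{eq:U}
e^{2U}|d\xi_p|^2,\qquad U=\log\lambda_j+\Theta(\lambda_jx_p)+\Theta(\lambda_jx_{p'}),
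\end{equation}
where $\Theta(r)=-\log\sin\min(r,\pi/2)$. By \eqref{eq:small} we have $\lambda_jx_p<\pi/2$ on $Z_p$, so this agrees with the collar metric there.

The metric $g^\lambda$ is complete and locally $C^{1,1}$. Each neck contains a flat cylinder $\{\lambda_jx_p\ge\pi/2,\ \lambda_jx_{p'}\ge\pi/2\}$, with circumference $2\pi\lambda_j$, height $h_j$ and geodesic boundary. Elsewhere the curvature is $-1$. This is the metric associated with Thurston's grafting. Such metrics are also used in \cite{HJ} to define the Liouville action for surfaces with holes.

If $h_j=0$, then \eqref{eq:U} is the smooth metric $\lambda_j^2|d\xi_p|^2/\sin^2(\lambda_jx_p)$. So if all the $h_j$ vanish, $g^\lambda$ is the complete hyperbolic metric of $X_{t,\tau}$ and $\ell_j=2\pi\lambda_j$.

\begin{proof}[Proof of Corollary~\ref{cor:length}]
The equations $h_j=0$ read
\begin{equation}\label{eq:close}
\lambda_j=\pi s_j+s_j\lambda_jA_j(\lambda_1^2,\dots,\lambda_k^2,t,\tau).
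\end{equation}
Regard $s$ as independent of $t$. At the origin the Jacobian of this system in $\lambda$ is the identity, so it has an analytic solution $\lambda(s,t,\tau)$. This solution satisfies $\lambda_j=\pi s_j/(1-s_jA_j)$, so $\lambda_j>0$ when $s_j>0$. Imposing \eqref{eq:s} proves the corollary, with $e_j=A_j/(1-s_jA_j)$. By the Appendix, the statement does not depend on the admissible coordinates.
\end{proof}

Substituting $\mu_j=\lambda_j(s,t,\tau)^2$ therefore maps $\cO$ into $\cA$. If some $t_j$ vanish, then the corresponding $\lambda_j$ vanish, and $x_p^{-2}|d\xi_p|^2$ supplies the two cusps at each such node.

\begin{proof}[Proof of Theorem~\ref{thm:fiber}]
We check the three kinds of chart, making the substitution just described.

(1) Take a disc in the interior of $K$, with a holomorphic fiber coordinate $\eta$ from \S\ref{sec:plumb}. As a smooth function on the disc, $\eta$ is affine in $\tau$. Let $\delta$ be the developing map of $e^{2v}g_\tau$ to the upper half-plane, normalized at one point and direction. It is obtained by integrating, along paths, a linear differential equation whose coefficients are analytic in $(\mu,t,\tau)$. Hence $\delta$ is analytic in these parameters, with values in the continuous functions. It is also holomorphic in $\eta$. For a fixed loop $\Gamma$, Cauchy's formula
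\[
\delta(\eta_0)=\frac1{2\pi i}\oint_\Gamma\frac{\delta\,d\eta}{\eta-\eta_0}
\]
shows that $\delta$ is jointly analytic in $\eta_0$ and the parameters. So is $f=\log(|\delta'|/\Im\delta)$. Points outside the interior of $K$ are covered by the formulas below.

(2) At a marked point, $f=\log|\xi_p'|-\log(1-y_p^{-1}\Re\alpha_p(z_p))$. This is analytic in $1/y_p$, $z_p$ and the parameters.

(3) On the $j$th neck write $x_p=y_p-r_p$ and $x_{p'}=y_{p'}-r_{p'}$. By \eqref{eq:xi}, the functions $r_p$, $r_{p'}$ and $\xi_p'$ are analytic in $z_p$, $z_{p'}$ and the parameters. Put
\[
B=\frac1{\rho x_p}=\frac{1-w}{1-\rho(1-w)r_p},\qquad B'=\frac1{\rho x_{p'}}=\frac{w}{1-\rho wr_{p'}},\qquad W=\frac{B'}{B+B'} .
\]
Here $B+B'>0$ for all $w\in[0,1]$, and $W\in[0,1]$. Since $\lambda_j(x_p+x_{p'})=\pi$, we have $\lambda_jx_p=\pi W$, and
\[
e^f=\frac{\lambda_j|\xi_p'|}{\rho\sin\lambda_jx_p}=|\xi_p'|\,(B+B')\,\frac{\pi W(1-W)}{\sin\pi W}.
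\]
The last factor is analytic and positive on $[0,1]$. As $s_j=\rho w(1-w)$ and $t_j=z_pz_{p'}$, it follows that $f$ is analytic in $\rho$, $w$, $z_p$, $z_{p'}$, $\tau$ and the $(s_l,t_l)$ with $l\ne j$.
\end{proof}

\section{The Liouville action}\label{sec:action}

Multiply $g_\tau$ by a fixed positive smooth function which equals $y_p^2$ on each $D_p$. The result, $\hat g$, is the flat metric $|dz_p/z_p|^2$ on $D_p$, so it defines a metric on every $X_{t,\tau}$. Let $\hat\kappa$ be its curvature. When all $h_j\geq0$, write $g^\lambda=e^{2u}\hat g$ and set
\[
I=\int_{X_{t,\tau}}\big(|du|_{\hat g}^2+2\hat\kappa u\big)\,d\hat A .
\]
At a marked point, with $y=y_p$,
\begin{equation}\label{eq:cusp}
u=-\log(y-a_p)+O(e^{-y}).
\end{equation}
This may be differentiated in $\log z_p$ and in the parameters. In particular $I$ is finite.

\begin{lemma}\label{lem:action}
There is $\cI\in\cO$ such that $I=\cI(\mu,t,\tau)-2\pi^2\sum_j\lambda_j$. Moreover $\cI(0,0,\tau)$ is the same integral for the complete hyperbolic metric on $\Sigma_\tau$.
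\end{lemma}

\begin{proof}
Cut the surface along the circles $C_p=\{y_p=6\}$. The integral over $K\setminus\bigcup\{y_p>6\}$ lies in $\cO$ by Proposition~\ref{prop:match}. On the remaining part of a neck, $\hat\kappa=0$ and $u=U+H$, where $H=\log|\xi_p'|$ is harmonic. By Green's formula,
\[
\int|du|^2=\int|dU|^2+\oint_{C_p\cup C_{p'}}(2U+H)\,\pa_nH .
\]
On $C_p$ we have $U=-\log S(\mu_j,x_p)$, so the boundary term lies in $\cO$.

We compute $\int|dU|^2$ in the coordinate $\xi_p$. The flat cylinder contributes nothing, and
\[
\int_x^{\pi/2\lambda}\lambda^2\cot^2(\lambda r)\,dr=\lambda\cot\lambda x+\lambda^2x-\frac{\pi\lambda}2 .
\]
Hence the half of the neck bounded by $C_p$ contributes
\[
\oint_{C_p}\Big(\frac{S_x}{S}(\mu_j,x_p)+\mu_jx_p\Big)\,d\phi_p-\pi^2\lambda_j,
\]
and the integral here lies in $\cO$. For a cusp, the same computation gives the same boundary terms with $\mu_p=\lambda_p=0$, and there is no contribution from infinity. Adding up proves both statements.
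\end{proof}

\begin{lemma}\label{lem:var}
For each $l$ we have $\pa_{\mu_l}\cI=2\pi\sum_j\mu_j\,\pa_{\mu_l}A_j$.
\end{lemma}

\begin{proof}
By analyticity it suffices to work where all $\mu_j>0$, $t_j\ne0$ and $h_j>0$. This is a non-empty open set, as one sees by fixing $\mu$ and taking $t$ small. Let a dot denote $\pa_{\mu_l}$, and let $\kappa$ and $dA$ be the curvature and area form of $g^\lambda$.

The function $u$ is locally $C^{1,1}$ jointly in position and $\mu$, and $\dot u$ and $|du|$ are $O(1/y)$ at the cusps. So we may integrate by parts:
\[
\dot I=2\int\dot u\,(\hat\kappa-\hat\Delta u)\,d\hat A=2\int\dot u\,\kappa\,dA=-2\int_{X_{t,\tau}}\dot u\,dA+2\int_{\mathrm{flat}}\dot u\,dA .
\]
The first term on the right is minus the derivative of the total area. By Gauss--Bonnet, this area is $2\pi(2g-2+n)+2\pi\sum\lambda_jh_j$.

On the $j$th flat cylinder, $\dot u=\dot\lambda_j/\lambda_j+\Re(d\dot\xi_p/d\xi_p)$. The function $\dot\xi_p$ is single-valued and holomorphic, so $d\dot\xi_p/d\xi_p$ has mean zero on each circle $x_p=\mathrm{const}$. The cylinder therefore contributes $4\pi h_j\dot\lambda_j$. Using \eqref{eq:h},
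\[
\dot I=2\pi\sum_j\big(h_j\dot\lambda_j-\lambda_j\dot h_j\big)=2\pi\sum_j\big(\mu_j\dot A_j-\pi\dot\lambda_j\big).
\]
Comparison with Lemma~\ref{lem:action} gives the result.
\end{proof}

\section{The Weil--Petersson metric}\label{sec:WP}

That a Liouville action is a Weil--Petersson potential goes back to Zograf and Takhtajan \cite{ZT}. We derive the form we need from the curvature of the fiber metric, following Wolpert \cite{W86,W07} and Schumacher \cite{Sch}.

A family of fiber metrics $e^\varphi|d\eta|^2$ defines the form $i\pa\dbar\varphi$ on the total space. We work over the set where all $t_j\ne0$, with the marked points removed. Let $\hat\Omega$ be this form for $\hat g$. It is supported away from the necks and cusps, where neither the family nor $\hat g$ depends on $t$. So $\fib\hat\Omega^2$ is a closed, real, analytic $(1,1)$-form in $\tau$ alone, and
\[
\fib\hat\Omega^2=2i\pa\dbar\psi
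\]
for an analytic function $\psi(\tau)$.

\begin{lemma}\label{lem:push}
Let $\Omega$ be the form associated with the hyperbolic metrics, or with the metrics $g^\lambda$ for a fixed $\lambda$. Then $\fib\Omega^2=2i\pa\dbar(\psi-I)$ in the sense of currents.
\end{lemma}

\begin{proof}
We have $\Omega=\hat\Omega+2i\pa\dbar u$, so $\Omega^2-\hat\Omega^2=i\pa\dbar[2u(\Omega+\hat\Omega)]$. On a fiber, $\Omega+\hat\Omega=(\hat\Delta u-2\hat\kappa)\,d\hat A$. If $u$ is smooth and vanishes near the marked points, the formula follows by integrating over the fibers. It extends to such functions of class $C^{1,1}$ by mollification.

In general, replace $u$ near each marked point by $u_T=\chi_0(y/T)u$, where $\chi_0$ is a cutoff equal to $1$ near $0$. Let $\eta=\log z_p$ and let $b,b'$ be base coordinates. By \eqref{eq:cusp}, uniformly in $T$,
\[
(u_T)_\eta=O\Big(\frac{\log y}y\Big),\quad(u_T)_{\eta\bar\eta}=O\Big(\frac{\log y}{y^2}\Big),\quad(u_T)_{b\bar\eta}=O(y^{-2}),\quad(u_T)_{b\bar b'}=O(y^{-1}).
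\]
So both fiber integrals converge as $T\to\infty$, by dominated convergence.
\end{proof}

For a marked point $p$, let $E_p$ be the Eisenstein series. It solves $\Delta E_p=2E_p$, equals $(x_p/2\pi)^2+O(1/y)$ at $p$, and is $O(1/y)$ at the other cusps. The Takhtajan--Zograf metric $g_{\TZ,p}$ of \cite{TZ} is $\int E_p|\nu|^2dA$.

\begin{lemma}\label{lem:pot}
With $\lambda_j=\ell_j/2\pi$ we have $g_{\WP}=\pa\dbar(\psi-I)$ and $g_{\TZ,p}=\frac3{2\pi}\pa\dbar a_p$.
\end{lemma}

\begin{proof}
Restrict to a holomorphic disc with coordinate $b$. The hyperbolic metric satisfies $\varphi_{\eta\bar\eta}=\frac12e^\varphi$. Put
\[
m=-\frac{\varphi_{b\bar\eta}}{\varphi_{\eta\bar\eta}},\qquad\nu=m_{\bar\eta},\qquad c=\varphi_{b\bar b}-\varphi_{\eta\bar\eta}|m|^2 .
\]
Then $\fib\Omega^2=2\big(\int c\,dA\big)\,i\,db\wedge d\bar b$. Differentiating the curvature equation gives $m_\eta+m\varphi_\eta=-\varphi_b$ and $(e^\varphi\nu)_\eta=0$. Expanding $c_{\eta\bar\eta}$ in a coordinate with $\varphi_\eta=0$ at the given point then yields the pointwise identity of \cite{Sch},
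\begin{equation}\label{eq:sch}
c-\tfrac12\Delta c=|\nu|^2 .
\end{equation}
At a marked point, in the coordinate $\eta=\log z_p$, formula \eqref{eq:cusp} gives
\[
m=O(1),\qquad\nu=O(e^{-y/2}),\qquad c=\frac{2(a_p)_{b\bar b}}{y-a_p}+O(e^{-y/2}).
\]
So the lift $\pa_b+m\pa_\eta$ of $\pa_b$ is tangent to the marked sections, and $\nu$ is the harmonic representative of $\pa_b$. The flux of $c$ through each cusp is zero. Integrating \eqref{eq:sch} therefore gives $\int c\,dA=\|\pa_b\|^2_{\WP}$, and the first formula follows from Lemma~\ref{lem:push}.

For the second formula, which is due to Wolpert \cite{W07}, multiply \eqref{eq:sch} by $E_p$ and apply Green's formula. Only the cusp $p$ contributes, and
\[
\int E_p|\nu|^2dA=-\frac12\lim_{y\to\infty}\oint(E_p\,\pa_yc-c\,\pa_yE_p)\,d\arg z_p=\frac3{2\pi}(a_p)_{b\bar b}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WP}]
Work first in plumbing coordinates, and define
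\[
F=\psi-\cI+2\pi\sum_j\mu_jA_j\in\cO .
\]
By Lemma~\ref{lem:var},
\begin{equation}\label{eq:Fmu}
F_{\mu_j}=2\pi A_j .
\end{equation}
Let $G$ be the expression in braces in \eqref{eq:max}. Since $\log|t_j|^2=-2/s_j$, equations \eqref{eq:Fmu} and \eqref{eq:h} give $\pa_{\lambda_j}G=-4\pi h_j$. So $\lambda_j=\ell_j/2\pi$ is a critical point of $G$. On a fixed small cube the Hessian of $G$ in $\lambda$ is $-4\pi\operatorname{diag}(1/s_j)+O(1)$. For small $t$, the function $G$ is thus strictly concave, and this critical point is its unique maximum.

At the maximum, $\mu_jA_j=\mu_j/s_j-\pi\lambda_j$. Hence
\[
\Phi=F+\sum_j\big(2\pi^2\lambda_j-2\pi\mu_jA_j\big)=\psi-\cI+2\pi^2\sum_j\lambda_j=\psi-I .
\]
This shows that $\Phi\in\cA$ and, by Lemma~\ref{lem:pot}, that $g_{\WP}=\pa\dbar\Phi$. The coefficients of $g_{\WP}$ lie in $\cA$ by the Appendix. Applying Lemmas~\ref{lem:push} and \ref{lem:pot} to the components of $\Sigma_\tau$ shows that $F(0,0,\tau)=\psi-\cI(0,0,\tau)$ is a potential for the stratum.

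Any other admissible coordinates have, after reordering, $\tilde t_j=t_je^{f_j}$ with $f_j$ holomorphic. Then \eqref{eq:max} holds in those coordinates with $F$ replaced by $F-2\pi\sum\mu_j\Re f_j$.

To obtain \eqref{eq:gWP}, regard $G$ as a function of $\mu$. Its Hessian in $\mu$ is $-\pi^2\Lambda$, where
\[
\Lambda_{jl}=\lambda_j^{-3}\delta_{jl}-\pi^{-2}F_{\mu_j\mu_l},
\]
and $\pa'G_{\mu_j}=\pi\sigma_j$. Differentiating the equations $G_{\mu_j}=0$ gives $\pi\dbar\mu=\Lambda^{-1}\bar\sigma$. Since $\pa\Phi=\pa'G$, it follows that
\[
g_{\WP}=\pa'\dbar'F+\sum_{j,l}(\Lambda^{-1})_{jl}\,\sigma_j\bar\sigma_l .
\]
The Neumann series shows that $(\Lambda^{-1})_{jl}-\lambda_j^3\delta_{jl}\in\lambda_j^3\lambda_l^3\cA$.
\end{proof}

The Taylor series in $s$ at the corner $s=0$ is obtained by putting $t=0$ in $F$. By \eqref{eq:Fmu} it is therefore determined by the potential of the stratum and the functions $a_p(\mu,0,\tau)$. For example, Lemma~\ref{lem:pot} applied to $\Sigma_\tau$ gives
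\[
\pa\dbar F(\mu,0,\cdot)=g_{\WP}(\Sigma_\tau)+\sum_j\frac{\ell_j^2}3\big(g_{\TZ,p}+g_{\TZ,p'}\big)+O(|\mu|^2),
\]
where $p,p'$ form the $j$th node. This recovers the correction term found in \cite{OW}.

\begin{proposition}\label{prop:uniform}
There is an absolute constant $\epsilon_0>0$ with the following property. In the coordinates of \S\ref{sec:plumb}, at $\tau=0$, the series for $F$ in $(\mu,t,\bar t)$ and the series for $\ell_j$ and $\Phi$ in $(s,t,\bar t)$ converge on the polydisc of radius $\epsilon_0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:match} and the formulas in Lemma~\ref{lem:action}, the functions $A_j$ and $\cI$ are holomorphic on a polydisc of absolute radius, with $|A_j|\le1/5$. Apply the implicit function theorem to \eqref{eq:close}, using the maximum norm on $\C^k$.
\end{proof}

\section{The Ricci and Takhtajan--Zograf metrics}\label{sec:ricci}

Write $V_j=t_j\pa_{t_j}=\frac12(s_j^2\pa_{s_j}-i\pa_{\theta_j})$.

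\begin{proposition}\label{prop:ricci}
Each $g_{\TZ,p}$ has a potential in $\cA$. The Ricci metric of $g_{\WP}$ is
\begin{equation}\label{eq:ric}
-\operatorname{Ric}=\frac34\sum_js_j^2\Big|\frac{dt_j}{t_j}\Big|^2+\pa\dbar f,
\end{equation}
where $f$ is an analytic function of $s$, $t$, $\tau$ and the $t_j/s_j^3$. In particular both metrics have smooth coefficients on $\hM$ in the frame $dt_j/t_j$, $d\tau_i$, with convergent Taylor series. The scalar curvature of $g_{\WP}$ tends to $-\infty$ at the boundary of $\oM$.
\end{proposition}

\begin{proof}
The first statement follows from Lemma~\ref{lem:pot}, since $a_p\in\cO$.

Let $\mathsf G$ be the matrix of $g_{\WP}$ in the frame $V_j$, $\pa_{\tau_i}$. We have $\sigma_l(V_j)\in\delta_{jl}+t_j\cA$. So by \eqref{eq:gWP}, the row of $\mathsf G$ belonging to $V_j$ has entries in $\lambda_j^3\cA+t_j\cA$. Divide this row by $\lambda_j^3$, for each $j$. The resulting matrix is analytic in the stated variables. At the origin it is block triangular, and its diagonal blocks are the identity and the Weil--Petersson metric of the stratum. Hence $\log\det\mathsf G=3\sum\log s_j+f$ with $f$ as claimed. This gives \eqref{eq:ric}, because $V_j\bar V_j\log s_j=s_j^2/4$.

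Now use the frame $s_j^{-3/2}V_j$, $\pa_{\tau_i}$. In this frame $g_{\WP}$ tends to a positive definite matrix at the origin, by \eqref{eq:gWP}. Since $\pa_{\theta_j}f$ vanishes to infinite order at $s_j=0$, we have
\[
V_j\bar V_jf=O(s_j^3),\qquad V_j\bar V_lf=O(s_j^2s_l^2)\ \ (j\ne l),\qquad V_j\pa_{\bar\tau_i}f=O(s_j^2).
\]
So $\pa\dbar f$ is bounded in this frame, while the first term of \eqref{eq:ric} has diagonal entries $3/(4s_j)$. The trace of $-\operatorname{Ric}$ therefore tends to $+\infty$ if $k\ge1$.
\end{proof}

\section{Fenchel--Nielsen coordinates}\label{sec:FN}

On each side of a pants curve, choose a seam joining it to another boundary component or cusp of the adjacent pair of pants. The twist is the signed distance between the feet of the two seams, and the twist angle is $2\pi$ times the twist divided by the length.

\begin{proof}[Proof of Theorem~\ref{thm:FN}]
It suffices to work in plumbing coordinates. As in \S\ref{sec:close}, the holonomy of $(K,e^{2v}g_\tau)$ is analytic in $(\mu,t,\tau)$. For a given seam, let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be the holonomy of the curve or cusp at its far end.

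A pants curve which is not pinched has hyperbolic holonomy at the origin, so its length lies in $\cO$. Conjugate its axis to the imaginary axis. The foot of a seam is then at height $\sqrt{-b/c}$, since $-b/c$ is the product of the fixed points of the other holonomy. This product is finite and positive at the origin. Hence the components of $\beta$ lie in $\cO$.

For a cusp $p$ at the $j$th node, normalize the developing map on $Z_p$ to be
\[
\delta=\frac2{\lambda_j}\tanh\frac{\lambda_j(\phi_p+ix_p)}2 .
\]
This is a local isometry from \eqref{eq:collar} to the upper half-plane. It is even in $\lambda_j$, and hence analytic in $\mu_j$. The perpendiculars to the short geodesic are the lines $\phi_p=\phi$, and the reflection in such a line has matrix
\[
e^{2\phi Y}J,\qquad Y=\begin{pmatrix}0&1\\\mu_j/4&0\end{pmatrix},\quad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The line is the seam exactly when the product of this matrix with $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ has trace zero, that is, when
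\[
\frac{\tanh\lambda_j\phi}{\lambda_j}=\frac{a-d}{2c-\mu_jb/2}.
\]
At the origin $c\neq0$, because the other holonomy does not fix the cusp at $\infty$. So this equation has a solution $\phi=\phi_p^0\in\cO$.

By \eqref{eq:sum}, the angle between the two feet is $\omega_j=\theta_j-\phi_p^0-\phi_{p'}^0$; this fixes our sign convention. Also $2\pi^2/\ell_j=1/s_j-A_j$, since $h_j=0$. Therefore
\[
q_j=t_j\exp\big(A_j-i\phi_p^0-i\phi_{p'}^0\big).
\]

The analytic map $(\mu,t,\tau)\mapsto(\mu,q,\beta)$ has block triangular differential at the origin. The differential is invertible, because $\beta(0,0,\cdot)$ are Fenchel--Nielsen coordinates for $\Sigma_\tau$. Inverting the map gives the converse. The last statement follows from $s_j=\lambda_j/(\pi+\lambda_jA_j)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:def}]
By compactness, finitely many relatively compact charts of the kinds above cover $\oM$ and its universal curve. In each chart the metrics are built from restricted analytic functions, the holomorphic coordinates and the logarithms of their absolute values. So they are definable.

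Similarly, cover $[0,B]^N\times[0,2\pi]^N$ by finitely many boxes on which Theorem~\ref{thm:FN} applies. On each box, $(t,\tau)$ is a restricted analytic function of $(\ell^2,q,\beta)$, and $q_j$ is a definable function of $(\ell_j,\omega_j)$.
\end{proof}

\section{The exponentially small terms}\label{sec:exp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We show that $g_{\WP}$ has no non-zero local Killing field. Teichm\"uller space is simply connected, and the metric is real-analytic by the case $k=0$ of Theorem~\ref{thm:WP}. By Nomizu's theorem \cite{Nomizu}, a Killing field on a connected open set therefore extends to a global Killing field $V$.

Along an integral curve of $V$, both $|V|$ and the scalar curvature are constant. By Proposition~\ref{prop:ricci}, the curve stays in the preimage of a compact subset of $\M$. Closed balls of some fixed radius about the points of this preimage are compact. So the curve is defined for all time, and $V$ generates a one-parameter group of isometries. But every Weil--Petersson isometry is induced by an element of the extended mapping class group, by Masur and Wolf \cite{MW} and, in the remaining low-dimensional cases, Brock and Margalit \cite{BM}. This group is countable, so $V=0$. This proves the first assertion.

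The $\theta_j$-derivatives of the coefficients of $g_{\WP}$ vanish to infinite order on $s_j=0$. If all the coefficients were real-analytic at a point of this face, these derivatives would vanish nearby. Then $\pa_{\theta_j}$ would be a local Killing field, which is impossible.
\end{proof}

At a maximal degeneration the exponentially small terms have additional structure.

\begin{proposition}\label{prop:factor}
If $k=N$, then $F(\mu,t)=F(\mu,0)+\Re f(\mu,t)$, where $f$ is analytic in $(\mu,t)$ and holomorphic in $t$.
\end{proposition}

\begin{proof}
We must show that $F$ is pluriharmonic in $t$. By analyticity we may fix $\lambda$ with all $\lambda_j>0$, and let $t$ range over a small ball on which all $h_j>0$. The hyperbolic part of $(X_t,g^\lambda)$ then consists of pairs of pants with fixed boundary lengths, so up to isometry it does not depend on $t$.

Attach a half-infinite flat cylinder to each geodesic boundary of these pants, with coordinate $\zeta_p$, $0<|\zeta_p|\le1$. Plumbing by $\zeta_p\zeta_{p'}=\tilde q_j$ gives a holomorphic family $Y_{\tilde q}$ with fiber metrics. The surface $(X_t,g^\lambda)$ is isometric to $Y_{\tilde q(t)}$, where $\tilde q(t)$ is continuous and $\log|\tilde q_j|=-h_j/\lambda_j$. The classifying map $\tilde q\mapsto t$ is holomorphic and has the continuous right inverse $\tilde q(t)$. By invariance of domain it is injective on an open set, hence biholomorphic there, and the two holomorphic families are isomorphic. By \eqref{eq:h}, the function $A_j=\log|\tilde q_j/t_j|-\pi/\lambda_j$ is pluriharmonic.

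On each pair of pants and each cylinder of $Y_{\tilde q}$, the metric is independent of $\tilde q$ in a suitable holomorphic fiber coordinate. So $\Omega^2=0$ almost everywhere. There are no variables $\tau$, so $\psi$ is constant, and Lemma~\ref{lem:push} shows that $I$ is pluriharmonic. Hence so are $\cI$ and $F$.
\end{proof}

\section*{Appendix: Exp-analytic functions}

In the charts of \S\ref{sec:plumb}, each holomorphic defining function $t_j$ or $z_p$ has the form $\zeta=\exp(-1/r+i\vartheta)$. Here $\vartheta$ is an angular coordinate and $r$ is a product of boundary defining functions. Such a function is smooth. It is analytic where $r>0$ and vanishes to infinite order where $r=0$. The same is true of $\zeta/r^3$.

An analytic function of the resolved coordinates and of these quantities is therefore smooth. Its Taylor series at a point is that of the analytic function obtained by setting to zero the quantities which vanish there, so the series converges.

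For an element of $\cA$, the derivative in $\theta_j$ lies in $t_j\cA+\bar t_j\cA$, so it vanishes to infinite order on $s_j=0$. The algebra $\cA$ is preserved by $\pa_{\tau_i}$, $V_j$ and their conjugates, because $V_js_j=s_j^2/2$. It does not depend on the admissible coordinates: if $\tilde t_j=t_je^{f_j}$ with $f_j$ holomorphic, then $\tilde s_j=s_j/(1-s_j\Re f_j)$.

\end{document}
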